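\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cH}{\mathcal H}
\newcommand{\ol}{\overline}
\newcommand{\wt}{\widetilde}
\newcommand{\ve}{\varepsilon}
\numberwithin{equation}{section}

\begin{document}

\title{Dispersive estimates for the cubic NLS and mKdV equations on the line with $L^1$ data}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the cubic nonlinear Schr\"odinger equation ($k=2$) and the modified KdV equation ($k=3$) on $\R$.
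We prove $\|u(t)\|_{L^\infty}\le C|t|^{-1/k}\|u_0\|_{L^1}$, with $C$ depending only on the scale invariant norm $\|u_0\|_{L^1}$, for defocusing data of any size and for focusing data below the sharp threshold $\|u_0\|_{L^1}=\pi/2$.
No weight is imposed on the data.
We also obtain the same decay for all soliton free data in $L^1\cap L^2$, and for $k=2$ the Zakharov--Manakov law for $|u|$.
The proof rests on a triangular factorization of the Jost solutions of $u_0$, evaluated along backward characteristics.
\end{abstract}

\section{Introduction and main results}

This paper concerns the decay in time of solutions of the cubic nonlinear Schr\"odinger equation (NLS) and of the complex modified Korteweg--de Vries equation (mKdV),
\begin{align}
i\partial_tu+\partial_x^2u&=2\kappa|u|^2u &&(k=2),\label{nls}\\
\partial_tu+\partial_x^3u&=6\kappa|u|^2\partial_xu &&(k=3),\label{mkdv}
\end{align}
on $\R$, with $u(0)=u_0$. The sign $\kappa=1$ is defocusing, $\kappa=-1$ is focusing, and $k$ denotes the order of the equation.
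Both equations are integrable \cite{ZS,AKNS}. They are the basic examples of long range nonlinearities: even small solutions do not behave linearly as $t\to\infty$.

Schwartz data give global Schwartz solutions, and for each $t$ the map $u_0\mapsto u(t)$ extends continuously to $L^2$ (see \cite{Ts} for NLS and \cite{HKV} for both equations). By a solution we always mean this extension. We write $\|\cdot\|_p$ for the norm of $L^p(\R)$.

Our subject is the dispersive estimate
\begin{align}\label{disp}
\|u(t)\|_\infty\le C(\|u_0\|_1)\,|t|^{-1/k}\|u_0\|_1,\qquad t\ne0 .
\end{align}
For $\kappa=0$ it is elementary. For $\kappa=\pm1$ it is a critical statement, since $\|u_0\|_1$ and \eqref{disp} are invariant under the symmetry $u\mapsto\mu u(\mu^kt,\mu x)$. They are also invariant under translations.

The rate $|t|^{-1/k}$ is well known for localized data.
For NLS, Hayashi and Naumkin \cite{HN98} obtained it for small data with $\langle x\rangle^su_0\in L^2$ and $u_0\in H^s$, $s>1/2$; see also \cite{KP,IT15}.
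Large data have been treated by inverse scattering. The asymptotic formula of Zakharov and Manakov \cite{ZM} was proved for $\langle x\rangle u_0\in L^2$, $u_0\in H^1$ in \cite{DZ03,DMM,BJM}, and Cuccagna and Pelinovsky \cite{CP} proved the decay of soliton free solutions when $\langle x\rangle^su_0\in L^2$, $s>1/2$.
For mKdV, weighted data are treated in \cite{DZ93,HN99,GPR,CL}.
Scaling critical results are known for special classes, such as sums of Dirac masses on a lattice \cite{BV} and small data with self-similar structure \cite{CCV}.

Much less is known without weights. Ifrim and Tataru \cite{IT23} proved space-time bounds for small $L^2$ data, which do not give pointwise decay.
Fan, Killip, Vi\c{s}an and Zhao \cite{FKVZ} proved dispersive estimates without weights for the mass-critical NLS, which is quintic on $\R$. Their argument uses global space-time bounds that imply scattering, and scattering fails for \eqref{nls}.
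To our knowledge, \eqref{disp} has remained open for \eqref{nls} and \eqref{mkdv}, even for small data.

To state the results we need the transfer matrix of a function $q\in L^1$. For $\lambda\in\R$ it is defined by
\begin{align}\label{transfer}
\partial_yS(y,y')=\begin{pmatrix}0&\kappa\ol{q(y)}e^{-i\lambda y}\\ q(y)e^{i\lambda y}&0\end{pmatrix}S(y,y'),\qquad S(y',y')=I,
\end{align}
and we write
\[
S(\infty,-\infty)=\begin{pmatrix}\ol a&\kappa\ol b\\ b&a\end{pmatrix},\qquad |a|^2-\kappa|b|^2=1 .
\]
The function $a=a[q]$ extends holomorphically to the upper half plane $\C_+$ and continuously to $\ol{\C_+}$.

\begin{definition}
We call $q\in L^1$ \emph{soliton free} if $a[q]$ has no zero in $\ol{\C_+}$.
\end{definition}

The next fact is known; the constant $\pi/2$ is due to Klaus and Shaw \cite{KS}.

\begin{proposition}\label{prop:free}
If $\kappa=1$, or if $\kappa=-1$ and $\|q\|_1<\pi/2$, then $q$ is soliton free.
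\end{proposition}

Our main result is the following.

\begin{theorem}\label{thm:main}
Let $u$ solve \eqref{nls} or \eqref{mkdv} with $u_0\in L^1\cap L^2$, and put $M=\|u_0\|_1$. There is an absolute constant $C$ such that, for all $t\neq0$,
\begin{itemize}
\item[(i)] $\|u(t)\|_\infty\le Ce^{CM}|t|^{-1/k}\|u_0\|_1$ if $\kappa=1$;
\item[(ii)] $\|u(t)\|_\infty\le C(\cos M)^{-C}|t|^{-1/k}\|u_0\|_1$ if $\kappa=-1$ and $M<\pi/2$.
\end{itemize}
\end{theorem}

\begin{remark}
The condition $u_0\in L^2$ only serves to define the solution. The $L^2$ norm does not enter the bounds.
\end{remark}

\begin{remark}
The number $\pi/2$ cannot be increased. If $\kappa=-1$ and $u_0=\gamma\operatorname{sech}x$ with $\gamma>1/2$, then $M=\pi\gamma$ and $a$ has a zero $\lambda_0\in\C_+$ \cite{SY}. For every $t$, this zero is an eigenvalue of the Zakharov--Shabat operator, which differs from a self-adjoint operator by a term of norm $2\|u(t)\|_\infty$. Hence $\|u(t)\|_\infty\ge\frac12\Im\lambda_0$.
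\end{remark}

Large focusing data decay as well when they are soliton free.

\begin{theorem}\label{thm:large}
Let $u$ solve \eqref{nls} or \eqref{mkdv} with soliton free $u_0\in L^1\cap L^2$. Then $\|u(t)\|_\infty\le C(u_0)|t|^{-1/k}$ for $|t|\ge1$.
\end{theorem}

For NLS we can also find the limiting amplitude. In particular, the rate $t^{-1/2}$ is exact whenever $b[u_0]\not\equiv0$.

\begin{theorem}\label{thm:asym}
Let $u$ solve \eqref{nls} with soliton free $u_0\in L^1\cap L^2$, and let $a=a[u_0]$. Then
\[
\lim_{t\to\infty}\Big\|\,4\pi t\,|u(t,x)|^2-2\kappa\log\big|a\big(-\tfrac{x}{2t}\big)\big|\,\Big\|_{L^\infty_x}=0 .
\]
\end{theorem}

We make no claim about the phase of $u$, nor about the optimality of the factor $e^{CM}$.

Let us describe the proof.
Its starting point is the method of Maeda, Sasaki, Segawa, Suzuki and Suzuki \cite{MSSSS} for linear quantum walks, which has predecessors in \cite{GS,EKT}.
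They construct Jost solutions from transfer matrices, obtain uniform bounds in a Banach algebra by triangulating these matrices, and finish with a van der Corput lemma for amplitudes in that algebra.
The system \eqref{transfer} is the continuum version of their transfer matrix equation, with the coin replaced by $u_0$. In our problem, however, the potential itself evolves, and $u(t,x)$ has to be recovered by solving a Riemann--Hilbert problem with an oscillating jump.

The nonlinear steepest descent method \cite{DZ93} factorizes this jump in one way on each side of a stationary point. This requires smoothness of $b$, and hence weights.
We use a different factorization at every frequency $\lambda$. We cut $u_0$ at the point $y=x+kt\lambda^{k-1}$, from which a free wave of that frequency reaches $x$ at time $t$, and we put the matrix of Jost solutions at this point in triangular form.
The two off-diagonal entries have bounded variation in $y$, with values in the algebra of bounded holomorphic functions and with variation controlled by $\|u_0\|_1$.
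It follows that they lie within $L^1$ distance $O(|t|^{-1/k})$ of bounded holomorphic functions.

The remaining tools are borrowed. The diagonal factor is removed by a variant of the scalar function $\delta$ of Deift and Zhou \cite{DZ93}. The $L^2$ bound in Section \ref{sec:scat} is the usual positivity argument \cite{Zh,DZ03}. The appendix uses a $\ol\partial$ extension in the spirit of \cite{DMM}.

The plan is as follows.
Section \ref{sec:ref} reformulates the problem as a nonlinear van der Corput lemma.
Section \ref{sec:lin} treats the linear case.
Section \ref{sec:jost}, the core of the paper, contains the estimates for Jost solutions and the proof of Proposition \ref{prop:free}.
Section \ref{sec:scat} compares them with the Jost solutions at time $t$.
Theorems \ref{thm:main} and \ref{thm:large} are proved in Section \ref{sec:proof}, and Theorem \ref{thm:asym} in Section \ref{sec:asym}.

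\section{Reformulation by transfer matrices}\label{sec:ref}

We cut the potential at $y\in\R$ and write
\[
S(\infty,y)=\begin{pmatrix}\ol{a_+}&\kappa\ol{b_+}\\ b_+&a_+\end{pmatrix},\qquad
S(y,-\infty)=\begin{pmatrix}\ol{a_-}&\kappa\ol{b_-}\\ b_-&a_-\end{pmatrix}.
\]
Both matrices have determinant one. Their product, in this order, is $S(\infty,-\infty)$. Therefore, for real $\lambda$ and every $y$,
\begin{align}\label{split}
a=a_+a_-+\kappa b_+\ol{b_-},\qquad
\ol a\,b_+-b\,\ol{a_+}=-b_-,\qquad
\ol a\,a_+-\kappa b\,\ol{b_+}=\ol{a_-}.
\end{align}
Put $m_+=e^{-i\lambda y}b_+$ and $m_-=e^{i\lambda y}\ol{b_-}$. Then \eqref{transfer} becomes
\begin{equation}\label{volt}
\begin{aligned}
a_+(y)&=1+\kappa\int_y^\infty\ol q\,m_+\,dx,& m_+(y)&=\int_y^\infty e^{i\lambda(x-y)}q\,a_+\,dx,\\
a_-(y)&=1+\kappa\int_{-\infty}^yq\,m_-\,dx,& m_-(y)&=\int_{-\infty}^y e^{i\lambda(y-x)}\ol q\,a_-\,dx.
\end{aligned}
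\end{equation}
These equations define the Jost solutions $a_\pm(y,\lambda)$, $m_\pm(y,\lambda)$ for all $\lambda\in\ol{\C_+}$.

We use the following classical fact \cite{ZS,AKNS}. If $q$ is Schwartz, so is $b[q]$; and if $u$ is a Schwartz solution of \eqref{nls} or \eqref{mkdv}, then
\[
a[u(t)]=a[u_0],\qquad b[u(t)]=e^{-it\lambda^k}b[u_0].
\]
Replacing $q$ by $q(x+\cdot)$ multiplies $b$ by $e^{-i\lambda x}$ and leaves $a$ unchanged. Thus $q=u_0$ and $v=u(t,x+\cdot)$ satisfy part (a) of the next assumption, with
\begin{align}\label{theta}
\theta(\lambda)=-t\lambda^k-x\lambda,\qquad \Lambda=k|t|.
\end{align}

\begin{assumption}\label{ass}
The functions $q$ and $v$ are Schwartz, and $\|q\|_1\le M$.
\begin{itemize}
\item[(a)] $a[v]=a[q]$ and $b[v]=e^{i\theta}b[q]$. Here $\theta$ is a real polynomial of degree $k\ge2$, and the leading coefficient of $\theta'$ is $\pm\Lambda$, $\Lambda>0$.
\item[(b)] For some $0<\delta\le1$ and $R\ge0$, the Jost solution of $q$ satisfies $|a_+(y,\lambda)|\ge\delta$ whenever $|y|\ge R$ and $\lambda\in\ol{\C_+}$.
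\end{itemize}
\end{assumption}

From now on, $X\lesssim Y$ means $X\le C_k(e^M/\delta)^{C_k}Y$, where $C_k$ depends only on $k$. We shall prove the following nonlinear van der Corput lemma.

\begin{theorem}\label{thm:vdc}
Under Assumption \ref{ass},
\[
|v(0)|\lesssim M\rho,\qquad \rho:=\Lambda^{-1/k}+(R/\Lambda)^{1/(k-1)} .
\]
\end{theorem}

\section{The linear case}\label{sec:lin}

Let $\cH^p$ be the Hardy space of $\C_+$, whose elements we identify with their boundary values. Recall that $\cH^\infty\cap L^p\subset\cH^p$, that $\cH^2\cdot\cH^2\subset\cH^1$, and that $\int_\R f\,d\lambda=0$ for $f\in\cH^1$. In particular, $\ol{\cH^2}$ is orthogonal to $\cH^2$. We denote by $\Pi$ the orthogonal projection of $L^2$ onto $\cH^2$.

The only fact about oscillation that we need is the following lemma. It is proved in the appendix.

\begin{lemma}\label{lem:osc}
Let $\phi$ be a real polynomial of degree $k\ge2$ such that $\phi'$ has leading coefficient $\pm\Lambda$. Then $1_{\{\phi'>0\}}e^{i\phi}=G+E$ on $\R$, where $G\in\cH^\infty$ and
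\[
\|G\|_\infty+\|E\|_\infty\le C_k,\qquad \|E\|_1\le C_k\Lambda^{-1/k}.
\]
The decomposition depends measurably on $\phi$. It commutes with translations of $\lambda$ and with the addition of a constant to $\phi$.
\end{lemma}

For $y\in\R$ let $\phi_y(\lambda)=\theta(\lambda)+y\lambda$. Applying the lemma to $\pm\phi_y$, we get
\begin{align}\label{Theta}
\Theta_y^\pm:=1_{\{\pm\phi_y'>0\}}e^{\pm i\phi_y}=G_y^\pm+E_y^\pm ,
\end{align}
with bounds independent of $y$. Note that $\pm\phi_y'(\lambda)>0$ means $\pm(y-Y(\lambda))>0$, where
\[
Y(\lambda):=-\theta'(\lambda).
\]

\begin{remark}
When $\kappa=0$ we have $b=\int qe^{i\lambda y}dy$, and so
\[
e^{i\theta}b=\int q(y)\big(\Theta_y^++\ol{\Theta_y^-}\big)dy .
\]
The terms containing $G_y^\pm$ give an element of $\cH^1$ and one of $\ol{\cH^1}$, and these have integral zero. Hence $2\pi|v(0)|=|\int e^{i\theta}b\,d\lambda|\le 2C_kM\Lambda^{-1/k}$. The next two sections carry out the nonlinear version of this argument.
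\end{remark}

\section{Jost solutions}\label{sec:jost}

\begin{lemma}\label{lem:jost}
Let $\|q\|_1\le M$.
\begin{itemize}
\item[(i)] The functions $a_\pm(y,\cdot)$ and $m_\pm(y,\cdot)$ belong to $\cH^\infty$ and are continuous on $\ol{\C_+}$, with $|a_\pm|\le\cosh M$ and $|m_\pm|\le\sinh M$. Uniformly in $(y,\lambda)$, they are Lipschitz functions of $q$ on bounded subsets of $L^1$.
\item[(ii)] Uniformly on $\ol{\C_+}$, $a_+(y,\cdot)$ tends to $1$ as $y\to\infty$ and to $a$ as $y\to-\infty$.
\item[(iii)] If $q$ is Schwartz, then as $|\lambda|\to\infty$ in $\ol{\C_+}$, uniformly in $y$,
\[
a_\pm=1+O(|\lambda|^{-1}),\quad m_+=\frac{iq(y)}\lambda+O(|\lambda|^{-2}),\quad m_-=\frac{i\ol{q(y)}}\lambda+O(|\lambda|^{-2}).
\]
\item[(iv)] If $\kappa=1$, then $|a_+|\ge1$. If $\kappa=-1$ and $M<\pi/2$, then $|a_+|\ge\cos M$.
\end{itemize}
\end{lemma}

\begin{proof}
The exponentials in \eqref{volt} have modulus at most one, so the $n$th iterate is bounded by $M^n/n!$. The even iterates make up $a_\pm$ and the odd ones $m_\pm$. This gives (i), and (ii) follows from \eqref{volt}.

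For (iii), an integration by parts gives
\[
m_+(y)=\frac i\lambda\,q(y)a_+(y)+\frac i\lambda\int_y^\infty e^{i\lambda(x-y)}\big(q'a_+-\kappa|q|^2m_+\big)dx .
\]
Thus $m_+=O(|\lambda|^{-1})$, and then $a_+=1+O(|\lambda|^{-1})$ by \eqref{volt}. Inserting these bounds and integrating by parts once more, we see that the last integral is $O(|\lambda|^{-1})$. The functions $a_-,m_-$ are handled in the same way.

For (iv), we use $\partial_ya_+=-\kappa\ol qm_+$ and $\partial_ym_+=-i\lambda m_+-qa_+$. If $\kappa=1$, then
\[
\partial_y(|a_+|^2-|m_+|^2)=-2\Im\lambda\,|m_+|^2\le0,
\]
and $|a_+|^2-|m_+|^2\to1$ as $y\to\infty$. Let $\kappa=-1$ and $\tau(y)=\int_y^\infty|q|$. On a half line $(y_0,\infty)$ where $a_+\neq0$, the quotient $z=m_+/a_+$ satisfies $-\partial_y|z|\le|q|(1+|z|^2)$. Hence $|z|\le\tan\tau$. Since $|\partial_y\log|a_+||\le|q||z|$, we get $|a_+|\ge\cos\tau\ge\cos M$ there. By continuity, $a_+$ never vanishes.
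\end{proof}

Proposition \ref{prop:free} follows from (ii) and (iv).

In the rest of this section and in the next, Assumption \ref{ass} is in force, and $a_\pm,b_\pm,m_\pm,a,b$ refer to $q$. Letting $y\to-\infty$ in (b), we see that $1/a\in\cH^\infty$ and $|a|\ge\delta$.

By \eqref{split}, for $|y|\ge R$ the matrix of Jost solutions has the triangular factorization
\begin{align*}
\begin{pmatrix}a_+&\kappa\ol{b_-}\\-b_+&a_-\end{pmatrix}
=\begin{pmatrix}a_+&0\\0&a_+^{-1}\end{pmatrix}
\begin{pmatrix}1&0\\-F_1&1\end{pmatrix}
\begin{pmatrix}1&\kappa F_2\\0&a\end{pmatrix},
\end{align*}
where
\[
F_1:=a_+b_+,\qquad F_2:=\ol{b_-}/a_+ .
\]
We evaluate it at $y=Y(\lambda)$. This is allowed outside the set
\begin{align}\label{Z}
Z:=\{\lambda\in\R:\ |Y(\lambda)|<R\},\qquad |Z|\le2(k-1)(R/\Lambda)^{1/(k-1)} .
\end{align}
The bound on $|Z|$ holds because each point of $Z$ is within $(R/\Lambda)^{1/(k-1)}$ of a zero of $\theta'$. If $R=0$, then $Z$ is empty.

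\begin{proposition}\label{prop:approx}
There are $g_1,g_2\in\cH^1\cap\cH^\infty$ and $e_1,e_2\in L^1\cap L^\infty$ with
\[
\|g_j\|_\infty+\|e_j\|_\infty\lesssim M,\qquad\|e_j\|_1\lesssim M\Lambda^{-1/k},
\]
such that $f_j:=g_j+e_j$ satisfy, for a.e.\ $\lambda\notin Z$,
\begin{align}\label{f}
f_1(\lambda)=e^{i\theta(\lambda)}F_1(Y(\lambda),\lambda),\qquad f_2(\lambda)=e^{-i\theta(\lambda)}F_2(Y(\lambda),\lambda).
\end{align}
\end{proposition}

\begin{proof}
By \eqref{volt},
\[
\partial_ya_+=-\kappa\ol qe^{-i\lambda y}b_+,\qquad \partial_yb_+=-qe^{i\lambda y}a_+,\qquad \partial_y\ol{b_-}=\ol qe^{-i\lambda y}a_- .
\]
Together with the first identity in \eqref{split}, this gives
\begin{align*}
\partial_yF_1&=-e^{i\lambda y}h_1,& h_1&:=q\,a_+^2+\kappa\ol q\,m_+^2,\\
\partial_yF_2&=e^{-i\lambda y}h_2,& h_2&:=\ol q\,a\,a_+^{-2}\qquad(|y|>R).
\end{align*}
The increment of $F_2$ across $[-R,R]$ is $e^{-i\lambda R}h_*$, where
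\[
h_*:=\frac{m_-(R,\lambda)}{a_+(R,\lambda)}-e^{2i\lambda R}\,\frac{m_-(-R,\lambda)}{a_+(-R,\lambda)} .
\]
By Lemma \ref{lem:jost} (i) and Assumption \ref{ass} (b), the functions $h_j(y,\cdot)$ and $h_*$ belong to $\cH^\infty$, and
\begin{align}\label{h}
\|h_j(y,\cdot)\|_\infty\lesssim|q(y)|,\qquad\|h_*\|_\infty\lesssim M .
\end{align}
Define
\begin{align}\label{fint}
f_1=\int_\R h_1(y,\cdot)\,\Theta_y^+\,dy,\qquad
f_2=\int_{|y|>R}h_2(y,\cdot)\,\Theta_y^-\,dy+h_*\Theta_R^- .
\end{align}
Since $F_1(\infty,\lambda)=F_2(-\infty,\lambda)=0$, we have \eqref{f}. Define $g_j$ and $e_j$ by replacing $\Theta^\pm$ in \eqref{fint} with $G^\pm$ and $E^\pm$, respectively. Then $g_j\in\cH^\infty$, and the stated bounds follow from \eqref{h} and Lemma \ref{lem:osc}.

It remains to show that $g_j\in L^1$. For real $\lambda$, integrating $\partial_yb_\pm$ from the nearer end of $\R$ gives
\begin{align}\label{tail}
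|b_\pm(y,\lambda)|\le|b(\lambda)|+\cosh M\int_{|x|\ge|y|}|q(x)|\,dx .
\end{align}
As $q$ and $b$ are Schwartz and $|Y(\lambda)|$ grows at least linearly, $f_j$ decays rapidly. Hence $g_j=f_j-e_j\in L^1$.
\end{proof}

The diagonal factor $a_+(Y(\lambda),\lambda)$ need not be close to a holomorphic function, so we keep only its modulus. Let $\ell(\lambda)=\log|a_+(Y(\lambda),\lambda)|$ for $\lambda\notin Z$ and $\ell=0$ on $Z$, and set
\begin{align}\label{outer}
\wt A(\lambda)=\exp\Big(\frac1{i\pi}\int_\R\frac{\ell(s)}{s-\lambda}\,ds\Big).
\end{align}

\begin{lemma}\label{lem:outer}
We have $\delta\le|\wt A|\le\cosh M$ on $\C_+$, $|\wt A|=e^\ell$ a.e.\ on $\R$, and $\wt A^{\pm1}-1\in\cH^2$.
\end{lemma}

\begin{proof}
We have $\log\delta\le\ell\le\log\cosh M$. Also $\ell\in L^1\cap L^2$, by \eqref{tail} and $|a_+|^2=1+\kappa|b_+|^2$. So the exponent $w$ in \eqref{outer} belongs to $\cH^2$, and $\Re w$ is the Poisson integral of $\ell$. Finally, $|e^{\pm w}-1|\le e^{|\Re w|}|w|$.
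\end{proof}

\section{Scattering theory}\label{sec:scat}

Let $r=e^{i\theta}b/\ol a$ be the reflection coefficient of $v$. Then $\|r\|_\infty\lesssim M$. If $\kappa=1$, then also $|r|^2=1-|a|^{-2}\le\tanh^2M$.

Using the Jost solutions of $v$ at $y=0$, we define on $\R$
\[
A=a_+[v],\qquad B=m_+[v],\qquad P=-\ol{m_-[v]/a},\qquad Q=\ol{a_-[v]/a}.
\]
By Lemma \ref{lem:jost}, the functions $A-1$, $B$, $\ol P$, $\ol Q-1$ belong to $\cH^2\cap\cH^\infty$. We do not control $\|v\|_1$, so we use this only qualitatively. The last two identities in \eqref{split}, applied to $v$, are the Marchenko equations
\begin{align}\label{mar}
B-r\ol A=P,\qquad A-\kappa r\ol B=Q .
\end{align}

\begin{lemma}\label{lem:trace}
We have $\int_\R(B-P)\,d\lambda=2\pi v(0)$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:jost} (ii) and (iii), both $B$ and $P$ equal $iv(0)/\lambda+O(\lambda^{-2})$ for large real $\lambda$. Thus $B-iv(0)/(\lambda+i)\in\cH^1$ and $P-iv(0)/(\lambda-i)\in\ol{\cH^1}$. The integral is therefore $\int2v(0)(1+\lambda^2)^{-1}d\lambda$.
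\end{proof}

Our approximate solution of \eqref{mar} consists of $\wt A$ and
\[
\wt B=g_1/\wt A,\qquad \wt P=-\ol{\wt Ag_2/a},\qquad \wt Q=\ol{(1-\kappa g_1g_2/a)/\wt A}.
\]
By Proposition \ref{prop:approx} and Lemma \ref{lem:outer},
\[
\wt B\in\cH^1\cap\cH^2,\qquad \wt P\in\ol{\cH^1}\cap\ol{\cH^2},\qquad \wt Q-1\in\ol{\cH^2},\qquad \|\wt A\|_\infty+\|\wt B\|_\infty\lesssim1 .
\]
Define the errors $\ve_1,\ve_2$ by
\begin{align}\label{err}
\wt B-r\ol{\wt A}=\wt P+\ve_1,\qquad \wt A-\kappa r\ol{\wt B}=\wt Q+\ve_2 .
\end{align}

\begin{lemma}\label{lem:err}
Almost everywhere outside $Z$,
\begin{align}\label{errform}
\ve_1=-\frac{e_1}{\wt A}-\ol{\Big(\frac{\wt Ae_2}{a}\Big)},\qquad
\ve_2=\kappa r\,\ol{\Big(\frac{e_1}{\wt A}\Big)}-\kappa\,\ol{\Big(\frac{e_1f_2+g_1e_2}{a\wt A}\Big)} .
\end{align}
Moreover, $\|\ve_j\|_\infty\lesssim M$ and $\|\ve_j\|_1\lesssim M\rho$.
\end{lemma}

\begin{proof}
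Let $\lambda\notin Z$, and evaluate the Jost solutions of $q$ at $y=Y(\lambda)$. Then $\wt A=\omega a_+$ with $|\omega|=1$. By \eqref{f} and the first identity in \eqref{split},
\[
\frac{f_1}{\wt A}=\ol\omega e^{i\theta}b_+,\qquad
\frac{\wt Af_2}a=\omega e^{-i\theta}\frac{\ol{b_-}}a,\qquad
\frac{1-\kappa f_1f_2/a}{\wt A}=\ol\omega\,\frac{a_-}a .
\]
The other two identities in \eqref{split} now give
\begin{align*}
f_1/\wt A-r\ol{\wt A}&=-\ol\omega e^{i\theta}b_-/\ol a=-\ol{\wt Af_2/a},\\
\wt A-\kappa r\,\ol{f_1/\wt A}&=\omega\,\ol{a_-}/\ol a=\ol{(1-\kappa f_1f_2/a)/\wt A}.
\end{align*}
Subtracting these from \eqref{err} yields \eqref{errform}.

On $Z$ we have $|\wt A|=1$, so the terms $\wt A$ and $1/\ol{\wt A}$ in $\ve_2$ cancel. Every other term in $\ve_1$ and $\ve_2$ contains $r$, $g_1$ or $g_2$. Hence $|\ve_j|\lesssim M$ on $Z$. The bounds follow from Proposition \ref{prop:approx} and \eqref{Z}.
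\end{proof}

Next we compare the two solutions. On $\cH^2\times\cH^2$, consider the bounded real-linear operator
\[
K(\alpha,\beta)=\big(\alpha-\kappa\Pi(r\ol\beta),\ \beta-\Pi(r\ol\alpha)\big).
\]
It is coercive:
\begin{equation}\label{coer}
\begin{aligned}
\Re\langle K(\alpha,\beta),(\alpha,\beta)\rangle&=\|\alpha\|_2^2+\|\beta\|_2^2-(1+\kappa)\Re\int r\,\ol{\alpha\beta}\,d\lambda\\
&\ge e^{-2M}\big(\|\alpha\|_2^2+\|\beta\|_2^2\big).
\end{aligned}
\end{equation}
Indeed, the integral drops out when $\kappa=-1$, and $1-\|r\|_\infty\ge1-\tanh M\ge e^{-2M}$ when $\kappa=1$.

\begin{proposition}\label{prop:rep}
The differences $\alpha=A-\wt A$ and $\beta=B-\wt B$ satisfy
\begin{align}\label{Keq}
K(\alpha,\beta)=-(\Pi\ve_2,\Pi\ve_1),\qquad \|\alpha\|_2+\|\beta\|_2\lesssim\|\ve_1\|_2+\|\ve_2\|_2 .
\end{align}
Furthermore,
\begin{align}\label{rep}
2\pi v(0)=-\int_\R\big(\ol A\,\ve_1+B\,\ol{\ve_2}\big)\,d\lambda .
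\end{align}
\end{proposition}

\begin{proof}
We have $\alpha,\beta\in\cH^2$ and $P-\wt P,\ Q-\wt Q\in\ol{\cH^2}$. Subtracting \eqref{err} from \eqref{mar} and applying $\Pi$ gives the equation in \eqref{Keq}. The inequality then follows from \eqref{coer}.

Again by \eqref{mar} and \eqref{err},
\begin{align*}
B\,\ol{\wt Q}-\ol Q\,\wt B&=B\,\ol{\wt A}-\ol A\,\wt B-B\,\ol{\ve_2},\\
P\,\ol{\wt A}-\ol A\,\wt P&=B\,\ol{\wt A}-\ol A\,\wt B+\ol A\,\ve_1 .
\end{align*}
Taking the difference, we obtain
\[
(B-P)+\Big[B(\ol{\wt Q}-1)-\ol Q\,\wt B\Big]-\Big[P(\ol{\wt A}-1)-\ol A\,\wt P\Big]=-\ol A\,\ve_1-B\,\ol{\ve_2}.
\]
The first bracket belongs to $\cH^1$ and the second to $\ol{\cH^1}$, so both have integral zero. Lemma \ref{lem:trace} gives \eqref{rep}.
\end{proof}

\section{Proof of Theorems \ref{thm:main} and \ref{thm:large}}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{thm:vdc}]
Insert $A=\wt A+\alpha$ and $B=\wt B+\beta$ in \eqref{rep}. By \eqref{Keq} and Lemma \ref{lem:err},
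\begin{align*}
2\pi|v(0)|&\le\|\wt A\|_\infty\|\ve_1\|_1+\|\wt B\|_\infty\|\ve_2\|_1+\|\alpha\|_2\|\ve_1\|_2+\|\beta\|_2\|\ve_2\|_2\\
&\lesssim\sum_{j=1,2}\big(1+\|\ve_j\|_\infty\big)\|\ve_j\|_1\lesssim M\rho.\qedhere
\end{align*}
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose first that $u_0$ is Schwartz. By Lemma \ref{lem:jost} (iv), Assumption \ref{ass} (b) holds for $q=u_0$ with $R=0$. We may take $\delta=1$ in case (i) and $\delta=\cos M$ in case (ii). Theorem \ref{thm:vdc}, with $v=u(t,x+\cdot)$ and \eqref{theta}, gives the required bound on $|u(t,x)|$ for every $x$.

In general, approximate $u_0$ in $L^1\cap L^2$ by Schwartz functions. The corresponding solutions converge to $u(t)$ in $L^2$, and hence a.e.\ along a subsequence. The bound passes to the limit.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:large}]
By Lemma \ref{lem:jost} (i)--(iii) and density, $a[u_0]\to1$ as $|\lambda|\to\infty$ in $\ol{\C_+}$. Since $a[u_0]$ has no zeros, there is $0<\delta\le1/3$ with $|a[u_0]|\ge3\delta$ on $\ol{\C_+}$. By Lemma \ref{lem:jost} (ii), there is $R$ such that $|a_+[u_0]|\ge2\delta$ for $|y|\ge R$.

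By Lemma \ref{lem:jost} (i), Assumption \ref{ass} (b) holds with these $\delta$ and $R$ for every $q$ in an $L^1$ neighborhood of $u_0$. For $|t|\ge1$ we have $\rho\le C(R)|t|^{-1/k}$. We conclude by approximation as before.
\end{proof}

\section{Proof of Theorem \ref{thm:asym}}\label{sec:asym}

For soliton free Schwartz data and each fixed $\lambda\in\R$, the solution of \eqref{nls} satisfies
\begin{align}\label{ZM}
\lim_{t\to\infty}4\pi t\,|u(t,-2t\lambda)|^2=2\kappa\log|a(\lambda)| .
\end{align}
This is the modulus of the Zakharov--Manakov formula, proved in \cite{DZ03} for $\kappa=1$ and in \cite{BJM} for $\kappa=-1$. We need no uniformity in \eqref{ZM}. It is supplied by the following lemma.

\begin{lemma}\label{lem:conv}
Let $(q_n,v_n)$ satisfy Assumption \ref{ass} with $\theta(\lambda)=-\lambda^2$, with $M$ and $\delta$ independent of $n$, and with $R=R_n\to0$. Suppose that $\int_{|y|>\eta}|q_n|\to0$ for every $\eta>0$, and that $(a[q_n](0),b[q_n](0))$ converges to a limit $(a_*,b_*)$. Then $|v_n(0)|$ converges.
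\end{lemma}

\begin{proof}
We suppress the index $n$, and all limits are taken as $n\to\infty$. Here $Y(\lambda)=2\lambda$ and $|Z|\to0$.

For each real $\lambda$ we have $\|q(e^{i\lambda y}-1)\|_1\to0$. Since the solution of \eqref{transfer} is Lipschitz in the $L^1$ norm of its coefficient, $(a(\lambda),b(\lambda))\to(a_*,b_*)$. For the same reason, $(a_+,b_+,b_-)$ tends to $(a_*,b_*,0)$ if $y<0$ and to $(1,0,b_*)$ if $y>0$. Hence $r$, $\ell$, $f_1$ and $f_2$ converge boundedly a.e.

By the last statement of Lemma \ref{lem:osc}, $E_y^\pm(\lambda)=e^{\pm iy^2/4}E_0^\pm(\lambda-y/2)$. So $y\mapsto E_y^\pm$ is bounded and continuous with values in $L^1$. By \eqref{h} and the concentration of $q$, we may replace $E^\pm_y$ by $e^{\pm i\lambda y}E^\pm_0$ in the definition of $e_j$, with an error tending to zero in $L^1$. The resulting integrals are
\[
F_1(-\infty,\cdot)E_0^+=ab\,E_0^+\qquad\text{and}\qquad F_2(\infty,\cdot)E_0^-=\ol b\,E_0^- .
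\]
By dominated convergence, $e_1$ and $e_2$ converge in $L^1$. Consequently $g_1=f_1-e_1$ converges locally in measure.

Let $c=\wt A(i)/|\wt A(i)|$. Then
\[
\wt A(\lambda)/c=\exp\Big(\frac1{i\pi}\int_\R\Big(\frac1{s-\lambda}-\frac s{1+s^2}\Big)\ell(s)\,ds\Big).
\]
Under the Cayley transform, the exponent is the Herglotz integral of $\ell$, and $\ell$ converges in $L^2$ of the circle. Thus $\wt A/c$ and $c\wt B=g_1c/\wt A$ converge locally in measure on $\R$, and they are uniformly bounded. By Lemma \ref{lem:err} and $|Z|\to0$, the functions $c\ve_1$ and $\ol c\ve_2$ converge in $L^1$. Being uniformly bounded, they also converge in $L^2$.

By \eqref{Keq}, $K(\ol c\alpha,c\beta)=-(\Pi(\ol c\ve_2),\Pi(c\ve_1))$. The operators $K$ converge strongly. They and their limit satisfy \eqref{coer}, so they are invertible with uniformly bounded inverses. Hence $\ol c\alpha$ and $c\beta$ converge in $L^2$. Finally, \eqref{rep} can be written as
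\[
2\pi c^2v(0)=-\int_\R\Big(\ol{(\wt A/c+\ol c\alpha)}\;c\ve_1+(c\wt B+c\beta)\,\ol{(\ol c\ve_2)}\Big)d\lambda ,
\]
and the right side converges. Since $|c|=1$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:asym}]
Suppose that the norm in the theorem exceeds some $\eta>0$ along a sequence $t_n\to\infty$. Schwartz approximations of the solution converge a.e.\ along a subsequence at each fixed time, and $a[q]$ is uniformly continuous in $q$. So we can find Schwartz solutions $u_n$, with $p_n:=u_n(0)\to u_0$ in $L^1$, and numbers $\lambda_n\in\R$ such that
\begin{align}\label{contra}
\big|4\pi t_n|u_n(t_n,-2t_n\lambda_n)|^2-2\kappa\log|a[p_n](\lambda_n)|\big|>\eta .
\end{align}
As in the proof of Theorem \ref{thm:large}, we may assume that all $p_n$ satisfy Assumption \ref{ass} (b) with the same $\delta$ and $R$. Passing to a subsequence, we may also assume that $(a[p_n](\lambda_n),b[p_n](\lambda_n))$ converges. By \eqref{ZM}, there are $T_n\ge n$ such that the left side of \eqref{contra}, with $t_n$ replaced by $T_n$, tends to zero.

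For $\tau>0$ put
\begin{align*}
q_{n,\tau}(y)&=\sqrt\tau\,e^{i\lambda_n\sqrt\tau y}\,p_n(\sqrt\tau y),\\
v_{n,\tau}(y)&=\sqrt\tau\,e^{i\lambda_n\sqrt\tau y-i\tau\lambda_n^2}\,u_n(\tau,-2\tau\lambda_n+\sqrt\tau y).
\end{align*}
The scattering data of $q_{n,\tau}$ at $\lambda$ are those of $p_n$ at $\lambda_n+\lambda/\sqrt\tau$. Completing the square in \eqref{theta}, we see that this pair satisfies Assumption \ref{ass} with $\theta=-\lambda^2$ and with $R/\sqrt\tau$ in place of $R$.

Now apply Lemma \ref{lem:conv} to the sequence obtained by interlacing the pairs with $\tau=t_n$ and those with $\tau=T_n$. It gives
\[
t_n|u_n(t_n,-2t_n\lambda_n)|^2-T_n|u_n(T_n,-2T_n\lambda_n)|^2\to0 .
\]
This contradicts \eqref{contra} and the choice of $T_n$.
\end{proof}

\appendix

\section{Proof of Lemma \ref{lem:osc}}

By rescaling $\lambda$, we may assume $\Lambda=1$. Let $z_1,\dots,z_{k-1}$ be the zeros of $\phi'$, and let $d(\xi)=\min_j|\xi-\Re z_j|$ for $\xi\in\R$. Then $|\phi'(\xi)|\ge d(\xi)^{k-1}$.

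Fix $c=c_k\in(0,1)$ with $(1+c)^{k-1}\le3/2$. If $\phi'(\xi)>0$ and $0\le\eta\le c\,d(\xi)$, then
\[
\Big|\frac{\phi'(\xi+i\eta)}{\phi'(\xi)}-1\Big|=\Big|\prod_j\Big(1+\frac{i\eta}{\xi-z_j}\Big)-1\Big|\le\frac12 .
\]
Integrating in $\eta$, we obtain in the same region
\begin{align}\label{imphi}
\Im\phi(\xi+i\eta)\ge\tfrac12\,\eta\,d(\xi)^{k-1}.
\end{align}

On $\ol{\C_+}$ define
\[
\chi(\xi+i\eta)=1_{\{\phi'(\xi)>0\}}\min\big\{1,\,(c\,d(\xi)-\eta)_+\big\},\qquad F=\chi e^{i\phi}.
\]
The function $\chi$ is $2$-Lipschitz, because $d$ vanishes where $\phi'$ changes sign. By \eqref{imphi}, $|F|\le1$. The derivative $\ol\partial F=e^{i\phi}\ol\partial\chi$ vanishes a.e.\ outside the set where $\phi'(\xi)>0$ and $c\,d(\xi)-1\le\eta\le c\,d(\xi)$. So \eqref{imphi} gives
\begin{align}\label{dbar}
|\ol\partial F(\xi+i\eta)|\le C_k\,e^{-d(\xi)}\,1_{\{\eta\le d(\xi)\}} .
\end{align}

For $z\in\ol{\C_+}$ let
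\[
w(z)=\frac1\pi\int_{\C_+}\Big(\frac1{z-\zeta}-\frac1{z-\ol\zeta+i}\Big)\ol\partial F(\zeta)\,d\xi\,d\eta,\qquad\zeta=\xi+i\eta .
\]
By \eqref{dbar}, $\ol\partial F$ is bounded and integrable. Hence $w$ is continuous, $|w|\le C_k$, and $\ol\partial w=\ol\partial F$ in $\C_+$. Therefore $G:=F-w$ belongs to $\cH^\infty$, with norm at most $C_k$.

For real $z$, the kernel has modulus $(2\eta+1)|z-\zeta|^{-1}|z-\ol\zeta+i|^{-1}$. By the Cauchy--Schwarz inequality, its integral over $z\in\R$ is at most
\[
\frac{\pi(2\eta+1)}{\sqrt{\eta(\eta+1)}}\le2\pi(1+\eta^{-1/2}).
\]
Together with \eqref{dbar}, this shows $\|w\|_{L^1(\R)}\le C_k$.

On $\R$ we have $E=(1_{\{\phi'>0\}}-\chi)e^{i\phi}+w$. The first term is bounded by one and vanishes outside $\{d<1/c\}$, a set of measure at most $2(k-1)/c$. This proves the bounds. The remaining assertions can be read off from the formulas for $\chi$ and $w$. \qed

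\end{document}
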